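\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{prob}[prop]{Problem}

\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\rH{{\mathrm H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Abelian actions]{Abelian actions on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an effective structure theorem for actions of finite abelian groups on rationally connected varieties of arbitrary dimension $n$. It implies that for every integer $d>2n^2(n+3)$ the group $(\bZ/d)^{n+1}$ admits no faithful action, and that all faithful actions of $(\bZ/d)^n$ are linearizable.
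\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a rationally connected complex variety of dimension $n\ge 1$, with a faithful action of a finite abelian group $G$. One would like to know which groups occur, and to describe their actions up to equivariant birationality. Actions can often be told apart by their classes in the symbols groups $\cB_n(G)$ of \cite{KPT}, or in the Burnside groups of \cite{BnG}; the combinatorial version of the latter decomposes into symbols groups \cite{TYZ}. These invariants do not tell us which actions exist. As noted in \cite[Section 6.1]{TYZ}, the classification is much less developed in higher dimensions than for surfaces.

The groups have been listed for $n=2$ in \cite{Blanc} and, recently, for $n=3$ in \cite{Loginov}. Write
$$
G\simeq \bZ/d_1\times \cdots \times \bZ/d_r, \quad 1<d_1\mid d_2\mid \cdots \mid d_r.
$$
Loginov shows that, for $n\le 3$, the group $G$ occurs if and only if
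\begin{equation}
\label{eqn:loginov}
\sum_{i=1}^r \left(1-\frac{1}{d_i}\right)\le n.
\end{equation}
He also shows that this condition is sufficient for all $n$, and asks whether it is always necessary. A basic instance is the prediction
\begin{equation}
\label{eqn:pred}
(\bZ/d)^{n+1}\subseteq G\quad \Longrightarrow \quad d\le n+1,
\end{equation}
with equality for the Fermat hypersurface of degree $n+1$. Two approaches apply in every dimension:
\begin{itemize}
\item {\em Fixed point theorems} \cite{Haution}, \cite{XuJ}, \cite{KZ} treat one prime at a time. They give \eqref{eqn:pred} for prime $d$, and in general show that $d$ divides $\prod_p p^{\lfloor n/(p-1)\rfloor}$. No argument that examines the Sylow subgroups separately can give a bound for $d$ that is subexponential in $n$ (see Section~\ref{sect:fermat}).
\item {\em Boundedness of Fano varieties} \cite{Birkar} implies that $G$ has a subgroup of bounded index generated by $n$ elements \cite{PS}, and that Fano type varieties with an action of $(\bZ/d)^n$, $d\gg 0$, are birationally toric \cite{Moraga}; see also \cite{Golota}. The constants are not explicit.
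\end{itemize}

In this paper, we obtain bounds that hold for groups of arbitrary order and are governed by the {\em polynomial}
$$
N=N(n):=2n^2(n+3).
$$
Our main result, Theorem~\ref{thm:main}, presents $X$, birationally, as a tower of equivariant fibrations of two kinds:
\begin{itemize}
\item projections $Y\times \bP^1\to Y$, with $G$ acting on $\bP^1$ via a character,
\item fibrations of some relative dimension $k$, for which the stabilizer of a general fiber acts on it through a group of order at most $N^k$.
\end{itemize}
Thus, for some $0\le k\le n$, there is a subgroup $H\subseteq G$ such that
\begin{equation}
\label{eqn:main}
H \text{ is generated by } n-k \text{ elements}, \quad \text{ and } \quad [G:H]\le N^k,
\end{equation}
and the action is linearizable when $k=0$. In Corollary~\ref{coro:main} we deduce, for every integer $d\ge 2$:
\begin{itemize}
\item if $(\bZ/d)^{n+1}\subseteq G$, then $d<N$;
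\item if $G$ has exponent $d\ge N$, then $|G|\le d^n$;
\item if $(\bZ/d)^{n}\subseteq G$ and $d>N$, then $X$ is rational and the $G$-action is linearizable.
\end{itemize}
Each of these statements fails with $N$ replaced by $n+1$. We thus prove \eqref{eqn:pred} up to a polynomial factor; we do not prove the sharp inequality \eqref{eqn:loginov}.

The proof uses the existence of Mori fiber spaces, but neither fixed points nor boundedness. Adjunction provides eigenfunctions of small degree that generate the function field (Section~\ref{sect:adj}). Their logarithmic derivatives are {\em invariant} functions, whose degrees are bounded independently of $G$. Either these invariants define a generically finite map, or $X$ splits off a torus (Section~\ref{sect:gauss}). In the first case, we bound the stabilizer of a subvariety swept out by chains of curves of small degree (Section~\ref{sect:chains}).

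\section{Generalities}
\label{sect:gen}

We work over $\bC$. Varieties are irreducible, and $G$ is a finite group.

\subsection*{Fibrations}
A {\em $G$-field} is a finitely generated extension $K/\bC$ with an action of $G$ by $\bC$-automorphisms, not necessarily faithful. It is the function field of a smooth projective $G$-variety. We say that $K$ is uniruled, or rationally connected, if this variety is. Subfields of a rationally connected field that contain $\bC$ are rationally connected, and a rationally connected field other than $\bC$ is uniruled.

An {\em eigenfunction} is an element $x\in K^\times$ such that
$$
g(x)=\chi(g)x, \quad \forall g\in G,
$$
for some character $\chi$. A {\em fibration} is a $G$-stable subfield
$$
\bC\subseteq K'\subsetneq K
$$
that is algebraically closed in $K$. Its {\em relative dimension} is $\trdeg(K/K')\ge 1$. Its {\em kernel} is the image in $\Aut(K)$ of the subgroup of $G$ acting trivially on $K'$. The fibration is {\em split} if
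$$
K=K'(t), \quad \text{ for some eigenfunction } t.
$$
A split fibration has relative dimension 1, and its kernel is cyclic.

\subsection*{Mori fiber spaces}
We use the following consequence of the equivariant Minimal Model Program \cite[Corollary 1.3.3]{BCHM}, \cite{Pro-MMP}. Every uniruled $G$-field is the function field of a normal projective $G$-variety $X$, with $\bQ$-Cartier canonical divisor $K_X$, admitting a surjective equivariant morphism with connected fibers
\begin{equation}
\label{eqn:mfs}
\pi: X\to B, \quad \dim(B)<\dim(X),
\end{equation}
where $B$ is projective and $-K_X$ is $\pi$-ample.

\subsection*{Seshadri constants}
Let $L$ be an ample $\bQ$-Cartier divisor on a normal projective variety $X$. For a smooth point $x\in X$ put
$$
\eps(L,x):=\inf_{C\ni x}\frac{L\cdot C}{\mult_x(C)},
$$
where $C$ runs over irreducible curves, and let
$$
\eps(L):=\sup_x \eps(L,x),
$$
the supremum over smooth points; see \cite[Section 5.1]{Laz}. For rational $\alpha>0$, we have $\eps(L,x)>\alpha$ if and only if $L-\alpha E_x$ is ample on the blowup of $x$, where $E_x$ is the exceptional divisor. This is an open condition on $x$.

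In Section~\ref{sect:chains}, we will need the differentiation lemma of Ein, K\"uchle, and Lazarsfeld \cite{EKL}, in the form given in \cite[Proposition 5.2.13]{Laz}:

\begin{lemm}
\label{lemm:ekl}
Let $S$ and $Y$ be smooth varieties, with $S$ affine, and $\cL$ a line bundle on $Y$. Let
$$
Z\subseteq Z^+\subseteq S\times Y
$$
be subvarieties, with $Z^+$ dominating $Y$. For every divisor $D\in |\mathrm{pr}_Y^*\cL|$ there exists a divisor $D'\in |\mathrm{pr}_Y^*\cL|$ that does not contain $Z^+$ and satisfies
$$
\mult_Z(D')\ge \mult_Z(D)-\mult_{Z^+}(D).
$$
\end{lemm}

\section{Adjoint linear systems}
\label{sect:adj}

For a Weil divisor $M$ on a normal projective variety $X$, we view
$$
\rH^0(X,M)=\{ f\in \bC(X)^\times \mid \dv(f)+M\ge 0\}\cup\{0\}
$$
as a subspace of the function field. We start with a standard criterion (see \cite{Demailly}, \cite{EKL}), stated for Weil divisors.

\begin{lemm}
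\label{lemm:adj}
Let $X$ be a normal projective variety of dimension $n$, and $L$ an ample $\bQ$-Cartier Weil divisor with $\eps(L)>2n$. Then $|K_X+L|$ defines a map that is birational onto its image.
\end{lemm}

\begin{proof}
Let $\sigma:\widetilde X\to X$ be a resolution such that the support of $\sigma^*L$ has simple normal crossings, and put
$$
\widetilde M:=K_{\widetilde X}+\lceil \sigma^*L\rceil.
$$
There is a dense open $U\subset X$, disjoint from the support of $L$, over which $\sigma$ is an isomorphism and on which $\eps(L,x)>2n$. Let $\tau:X'\to \widetilde X$ be the blowup of two distinct points $x,y\in U$. The divisors
$$
\tau^*\sigma^*L-2nE_x \quad \text{ and } \quad \tau^*\sigma^*L-2nE_y
$$
are nef and big, hence so is their average $P$. We have
$$
K_{X'}+\lceil P\rceil = \tau^*\widetilde M-E_x-E_y.
$$
By Kawamata--Viehweg vanishing, this divisor has no $\rH^1$, so that $|\widetilde M|$ separates $x$ and $y$. It remains to note that $\sigma_*\widetilde M=K_X+L$, whence
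$$
\rH^0(\widetilde X,\widetilde M)\subseteq \rH^0(X,K_X+L).
$$
\end{proof}

On a uniruled variety, we can arrange that the adjoint divisor is itself small.

\begin{prop}
\label{prop:small}
Let $K$ be a uniruled $G$-field of transcendence degree $n$. There exist a normal projective $G$-variety $X$ with function field $K$ and $\bQ$-Cartier canonical divisor, and a $G$-invariant $\bQ$-Cartier Weil divisor $M$ on $X$, such that
\begin{enumerate}
\item $M$ and $M-K_X$ are ample,
\item $|M|$ defines a map that is birational onto its image,
\item $\eps(M)\le 2n$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a model \eqref{eqn:mfs}. We represent $K_X$ by the $G$-invariant divisor of the form $du_1\wedge\cdots\wedge du_n$, where $u_1,\ldots,u_n$ is a transcendence basis of $K^G$. Let $A$ be the pullback of a $G$-invariant ample Cartier divisor on $B$, with $A=0$ if $B$ is a point. For integers $m,a\ge 0$ put
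$$
L(m,a):=-mK_X+aA.
$$
For fixed $m\ge 1$ and $a\gg 0$, this divisor is ample, and $\eps(L(m,a))$ is nondecreasing in $a$.

Let $m\ge 1$ be the {\em smallest} integer such that
$$
\eps(L(m,a))>2n, \quad \text{ for } a\gg 0.
$$
Such integers exist, since Seshadri constants of ample divisors are positive and homogeneous. Fix $a\gg 0$ and put
$$
M:=K_X+L(m,a)=L(m-1,a).
$$
Lemma~\ref{lemm:adj} gives (2). In particular, $m\neq 1$, since $|L(0,a)|$ contracts the fibers of $\pi$. Now (1) holds by the choice of $a$, and (3) by the minimality of $m$.
\end{proof}

\section{Logarithmic Gauss map}
\label{sect:gauss}

Let
$$
K=\bC(x_1,\ldots,x_s), \quad x_j\neq 0,
$$
be a field with transcendence basis $x_1,\ldots,x_n$. Define $c_{ij}\in K$ by
\begin{equation}
\label{eqn:cij}
\dlog x_j=\sum_{i=1}^n c_{ij}\dlog x_i, \quad j=1,\ldots,s.
\end{equation}
These are coordinates of the {\em logarithmic Gauss map} \cite{Kapranov} of the corresponding subvariety of $(\bC^\times)^s$. If the $x_j$ are eigenfunctions, then the forms $\dlog x_j$ are $G$-invariant, and hence so are the functions $c_{ij}$.

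The following is the analog for tori of the description of degenerate Gauss maps of subvarieties of abelian varieties \cite[Section 4]{GH}. The residue argument in the proof is classical, see, e.g., \cite{Rosenlicht}.

\begin{prop}
\label{prop:gauss}
Let $E$ be the algebraic closure in $K$ of the field generated over $\bC$ by the $c_{ij}$, and $q:=\trdeg(K/E)$. Then
$$
K=E(t_1,\ldots,t_q),
$$
for some Laurent monomials $t_1,\ldots,t_q$ in $x_1,\ldots,x_s$.
\end{prop}

\begin{proof}
We may assume that $q\ge 1$. The derivations
$$
\partial_i:=x_i\frac{\partial}{\partial x_i}, \quad i=1,\ldots,n,
$$
commute, and form a basis of the derivations of $K/\bC$. We have
$$
c_{ij}=\frac{\partial_i x_j}{x_j}, \quad \text{ so that } \quad \partial_lc_{ij}=\partial_ic_{lj}.
$$
For a derivation $\theta=\sum_l a_l\partial_l$, with $a_l\in K$, this gives
$$
\theta(c_{ij})=\sum_{l=1}^n a_l\,\partial_ic_{lj}.
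$$
Therefore, $\theta$ vanishes on $E$ if and only if
\begin{equation}
\label{eqn:system}
\sum_{l=1}^n a_l\, dc_{lj}=0\in \Omega_{K/\bC}, \quad j=1,\ldots,s.
\end{equation}
The forms $dc_{lj}$ come from $\Omega_{E/\bC}$, and the map
$$
K\otimes_E\Omega_{E/\bC}\to \Omega_{K/\bC}
$$
is injective. Thus \eqref{eqn:system} is a system of linear equations defined over $E$, and its space of solutions has a basis in $E^n$. We obtain a basis $\theta_1,\ldots,\theta_q$ of the derivations of $K/E$ such that
\begin{equation}
\label{eqn:const}
\theta_h(x_j)/x_j\in E, \quad \text{ for all } h,j.
\end{equation}

Since $E$ is algebraically closed in $K$, the subgroup of $K^\times/E^\times$ generated by the $x_j$ is free. Choose monomials $t_1,\ldots,t_\rho$ representing a basis. Then $K=E(t_1,\ldots,t_\rho)$, and $\rho\ge q$.

Suppose that $\rho>q$. By \eqref{eqn:const}, the vectors
$$
(\theta_1(t_i)/t_i,\ldots,\theta_q(t_i)/t_i), \quad i=1,\ldots,\rho,
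$$
lie in $E^q$, and so are linearly dependent over $E$. This gives a relation
$$
\sum_{i=1}^\rho e_i\dlog t_i=0\in \Omega_{K/E},
$$
with $e_i\in E$, not all zero. Let $V$ be a normal projective variety over $E$ with function field $K$. Taking residues, we find that
$$
\sum_{i=1}^\rho e_i\,\mathrm{ord}_D(t_i)=0,
$$
for all prime divisors $D\subset V$. Hence the integer matrix $(\mathrm{ord}_D(t_i))$ has rank less than $\rho$, and some nontrivial monomial in the $t_i$ has neither zeros nor poles on $V$. This monomial lies in $\rH^0(V,\cO_V)=E$, contrary to the choice of the $t_i$.
\end{proof}

Next, we bound the degrees of the $c_{ij}$.

\begin{lemm}
\label{lemm:degree}
Let $X$ be a normal projective model of $K$, and $M$ a Weil divisor on $X$. Assume that
$$
x_j=f_j/f_0, \quad f_0,\ldots,f_s\in \rH^0(X,M).
$$
Then for every nonzero $c=c_{ij}$ there are effective Weil divisors $P,Q$ with
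$$
\dv(c)=Q-P, \quad P\sim Q\sim K_X+(n+2)M.
$$
\end{lemm}

\begin{proof}
The divisors $D_l:=\dv(f_l)+M$ are effective, and $\dv(x_l)=D_l-D_0$. Put
$$
\omega:=\dlog x_1\wedge\cdots\wedge\dlog x_n, \quad D:=D_0+D_1+\cdots+D_n+D_j.
$$
By \eqref{eqn:cij}, replacing $x_i$ by $x_j$ in $\omega$ yields the form $c\,\omega$. A wedge product of logarithmic differentials has at most simple poles, so that
$$
P:=\dv(\omega)+D \quad \text{ and } \quad Q:=\dv(c\,\omega)+D
$$
are effective.
\end{proof}

\section{Chains of curves}
\label{sect:chains}

The next statement is a variant of the product theorem of Nadel and Campana \cite{Nadel}, \cite{Campana}. Fibrations arising from small Seshadri constants were studied in \cite{HK}. We give a complete proof, as we need equivariance and an explicit bound.

\begin{prop}
\label{prop:chains}
Let $X$ be a normal projective $G$-variety of positive dimension, $M$ a $G$-invariant ample $\bQ$-Cartier divisor, and $\lambda>\eps(M)$. Then there is a fibration $K'\subset \bC(X)$, of some relative dimension $k\ge 1$, such that the closure $F\subseteq X$ of a general fiber satisfies
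$$
M^k\cdot F\le (k\lambda)^k.
$$
\end{prop}

\begin{proof}
{\em Step 1: Curves.}
Every smooth point $x\in X$ lies on an irreducible curve $C$ with $M\cdot C\le \lambda\mult_x(C)$. Such pairs $(x,C)$ form countably many algebraic families, and in one of them the point $x$ sweeps out a dense subset of $X$. We pass to a subfamily that is generically finite over $X$, take the disjoint union of its $G$-translates, and shrink. This yields
\begin{itemize}
\item a smooth $G$-stable dense open $U\subseteq X$,
\item a finite \'etale $G$-equivariant cover $p:T\to U$, possibly disconnected,
\item a flat family of integral curves $C_t\subseteq X$, $t\in T$, with $C_{gt}=gC_t$,
\end{itemize}
such that
\begin{equation}
\label{eqn:curves}
p(t)\in C_t \quad \text{ and } \quad M\cdot C_t\le \lambda\mult_{p(t)}(C_t), \quad \forall t\in T.
\end{equation}

Let $S$ be a variety. We call a closed subset $Z\subseteq S\times X$ {\em saturated} if
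$$
(s,p(t))\in Z\quad \Longrightarrow \quad \{s\}\times C_t\subseteq Z.
$$
Let $Z$ be an irreducible closed subset meeting $S\times U$, and $W$ an irreducible component of
$$
\{(s,t)\in S\times T\mid (s,p(t))\in Z\}.
$$
The corresponding {\em successor} of $Z$ is
$$
Z^+:=\overline{\bigcup_{(s,t)\in W}\{s\}\times C_t}.
$$
Since $p$ is finite \'etale, $W$ is finite and surjective over $Z\cap (S\times U)$. Thus $Z^+$ is irreducible, contains $Z$, and has dimension at most $\dim(Z)+1$. It lies in every saturated set containing $Z$. Moreover, $Z$ is saturated if and only if it equals all of its successors. It follows that there is a chain
\begin{equation}
\label{eqn:chain}
Z=Z_0\subset Z_1\subset\cdots\subset Z_l, \quad \dim(Z_i)=\dim(Z)+i,
\end{equation}
in which each term is a successor of the previous one, and $Z_l$ is the smallest saturated set containing $Z$.

\medskip
\noindent
{\em Step 2: The fibration.}
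Let $S$ be a point. For $x\in U$, denote by $F_x\subseteq X$ the smallest saturated set containing $x$. It is irreducible and of positive dimension, and we have
\begin{equation}
\label{eqn:Fx}
F_{gx}=gF_x, \qquad F_y\subseteq F_x \quad \text{ for } y\in F_x\cap U.
\end{equation}

Now let $S=U$, and consider a chain \eqref{eqn:chain} starting from the diagonal. Let $k$ be its length. The fiber $(Z_k)_x$ is saturated and contains $x$, hence it contains $F_x$. Conversely, induction on $i$ shows that $(Z_i)_x\subseteq F_x$ for general $x$, because taking the closure of a constructible set commutes with passing to a general fiber. So there is a $G$-stable dense open $V\subseteq U$ over which $Z_k$ is flat, with reduced fibers
$$
(Z_k)_x=F_x, \quad \dim(F_x)=k.
$$
By \eqref{eqn:Fx}, for $x,y\in V$ we have $y\in F_x$ if and only if $F_y=F_x$. The morphism
$$
V\to \mathrm{Hilb}(X), \quad x\mapsto F_x,
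$$
is therefore $G$-equivariant, with irreducible fibers $F_x\cap V$. The function field $K'$ of its image is a fibration of relative dimension $k$.

\medskip
\noindent
{\em Step 3: The degree of a fiber.}
Let $F=F_x$, with $x\in V$. Choose a resolution $\nu:\widetilde F\to F$ and an affine dense open $S\subseteq F\cap V$ over which $\nu$ is an isomorphism. Since $F_s=F$ for all $s\in S$, the smallest saturated subset of $S\times X$ containing the diagonal of $S$ is $S\times F$. Thus a chain \eqref{eqn:chain} starting from this diagonal has length $k$. Passing to strict transforms, we write it as
$$
Z_0\subset Z_1\subset \cdots\subset Z_k=S\times \widetilde F.
$$
All $Z_i$ dominate $\widetilde F$.

Let $\alpha$ be a positive rational number with $\alpha^k<M^k\cdot F$. For sufficiently large and divisible $a$, the line bundle $\cL:=\nu^*\cO_X(aM)$ satisfies
$$
\dim \rH^0(\widetilde F,\cL)>\binom{a\alpha+k-1}{k}.
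$$
The right side is the rank of the bundle of $(a\alpha-1)$-jets of $\cL$. Hence the evaluation map from $\rH^0(\widetilde F,\cL)\otimes\cO_S$ to this bundle has nonzero kernel. A nonzero section of the kernel defines a divisor $D\in |\mathrm{pr}_{\widetilde F}^*\cL|$ whose multiplicities $\mu_i:=\mult_{Z_i}(D)$ satisfy
$$
\mu_0\ge a\alpha, \quad \mu_k=0.
$$

Fix $1\le i\le k$. By Lemma~\ref{lemm:ekl}, there is a divisor $D'\in |\mathrm{pr}_{\widetilde F}^*\cL|$ that does not contain $Z_i$ and has multiplicity at least $\mu_{i-1}-\mu_i$ along $Z_{i-1}$. Let $(s,t)$ be a general point of the component $W$ defining $Z_i$ as a successor of $Z_{i-1}$. Then $p(t)\in S$, the point $(s,p(t))$ lies on $Z_{i-1}$, and the strict transform of $\{s\}\times C_t$ is not contained in $D'$. Intersecting this curve with $D'$, we obtain
$$
aM\cdot C_t\ge (\mu_{i-1}-\mu_i)\mult_{p(t)}(C_t).
$$
By \eqref{eqn:curves}, we have $\mu_{i-1}-\mu_i\le a\lambda$. Summing over $i$ gives $\alpha\le k\lambda$, and the claim follows.
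\end{proof}

\section{Structure theory}
\label{sect:struct}

From now on, $G$ is {\em abelian}. We combine the results of the previous sections.

\begin{theo}
\label{thm:dich}
Let $K$ be a uniruled $G$-field of transcendence degree $n$. Then $K$ admits either a split fibration, or a fibration of some relative dimension $k$ whose kernel has order at most
$$
\bigl(2kn(n+3)\bigr)^k.
$$
\end{theo}

\begin{proof}
Let $X$ and $M$ be as in Proposition~\ref{prop:small}. Since $M$ is invariant and $G$ is abelian, $\rH^0(X,M)$ has a basis $f_0,\ldots,f_s$ of eigenfunctions. The eigenfunctions $x_j:=f_j/f_0$ generate $K$; we number them so that $x_1,\ldots,x_n$ is a transcendence basis. The functions $c_{ij}$ defined by \eqref{eqn:cij} are $G$-invariant. Hence the field $E$ of Proposition~\ref{prop:gauss} is $G$-stable, and
$$
K=E(t_1,\ldots,t_q),
$$
where the $t_i$ are eigenfunctions, algebraically independent over $E$. If $q\ge 1$, then $E(t_1,\ldots,t_{q-1})$ is a split fibration.

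Assume that $q=0$, i.e., that $K$ is algebraic over the field generated by the $c_{ij}$. Choose $\lambda>2n$ so close to $2n$ that
\begin{equation}
\label{eqn:lambda}
\bigl(k\lambda(n+3)\bigr)^k<\bigl(2kn(n+3)\bigr)^k+1, \quad k=1,\ldots,n.
\end{equation}
Since $\eps(M)\le 2n$, Proposition~\ref{prop:chains} applies. Let $K'$ be the resulting fibration, $k$ its relative dimension, and $\Gamma$ its kernel. Among the $c_{ij}$, we choose a transcendence basis $c_1,\ldots,c_k$ of $K/K'$. By Lemma~\ref{lemm:degree},
$$
\dv(c_i)=Q_i-P_i, \quad P_i\sim Q_i\sim K_X+(n+2)M,
$$
where $P_i$ and $Q_i$ are effective and $\bQ$-Cartier.

Let $F$ be the closure of a general fiber. It is not contained in the support of any $P_i$ or $Q_i$, and $\Gamma$ acts faithfully on it. The map
$$
(c_1,\ldots,c_k): F\dashrightarrow (\bP^1)^k
$$
is generically finite and $\Gamma$-invariant. Let $\nu:\widetilde F\to F$ be a resolution on which it is a morphism, and $H_i$ the polar divisor of $c_i$ on $\widetilde F$. The $H_i$ are nef, and the degree of the map is their intersection number. Thus
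$$
|\Gamma|\le H_1\cdots H_k.
$$
We have $H_i\le \nu^*P_i$, and the divisor
$$
(n+3)M-P_i\sim M-K_X
$$
is ample. So $(n+3)\nu^*M-H_i$ is the sum of an effective and a nef $\bQ$-divisor. Replacing the factors $H_i$ by the nef class $(n+3)\nu^*M$, one at a time, we obtain
$$
|\Gamma|\le (n+3)^k\, M^k\cdot F\le \bigl(k\lambda(n+3)\bigr)^k.
$$
As $|\Gamma|$ is an integer, we conclude by \eqref{eqn:lambda}.
\end{proof}

\begin{theo}
\label{thm:main}
Let $G$ be a finite abelian group acting faithfully on a rationally connected variety $X$ of dimension $n\ge 1$, and $N=2n^2(n+3)$. There is a tower of fibrations
$$
\bC=K_0\subset K_1\subset\cdots\subset K_\ell=\bC(X)
$$
in which every step $K_{i-1}\subset K_i$ is either split or has a kernel of order at most
$$
N^{\trdeg(K_i/K_{i-1})}.
$$
Let $k$ be the sum of the relative dimensions of the steps that are not split. Then $G$ has a subgroup of index at most $N^k$ generated by $n-k$ elements. If $k=0$, then $X$ is equivariantly birational to a linear representation of $G$.
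\end{theo}

\begin{proof}
Every $G$-stable subfield of $\bC(X)$ that strictly contains $\bC$ is uniruled. We construct the tower from the top, by repeated application of Theorem~\ref{thm:dich}.

Let $G_i\subseteq G$ be the subgroup acting trivially on $K_i$, so that
$$
G=G_0\supseteq G_1\supseteq\cdots\supseteq G_\ell=1,
$$
and $G_{i-1}/G_i$ is the kernel of the $i$-th step. There are $n-k$ split steps. For each of them, we lift a generator of the cyclic group $G_{i-1}/G_i$ to $G_{i-1}$. Let $H$ be the subgroup generated by these lifts. Then
$$
[G:H]=\prod_{i=1}^\ell\, [G_{i-1}:(H\cap G_{i-1})G_i]\le N^k,
$$
since the factors corresponding to split steps equal 1.

If $k=0$, then $\bC(X)$ is generated by $n$ algebraically independent eigenfunctions, which is the last assertion.
\end{proof}

\begin{coro}
\label{coro:main}
In the setting of Theorem~\ref{thm:main}, let $d\ge 2$ be an integer.
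\begin{enumerate}
\item If the exponent of $G$ divides $d$, then $|G|\le \max(d,N)^n$.
\item If $(\bZ/d)^{n+1}\subseteq G$, then $d<N$.
\item If $(\bZ/d)^{n-c}\subseteq G$, where $0\le c<n$ and $d>N^{c+1}$, then at least $n-c$ steps of the tower are split.
\item If $(\bZ/d)^{n}\subseteq G$ and $d>N$, then $X$ is equivariantly birational to a linear representation of $G$. In particular, $X$ is rational and $G$ is generated by $n$ elements.
\end{enumerate}
\end{coro}

\begin{proof}
Let $H$ and $k$ be as above, and $A\subseteq G$ a subgroup of exponent dividing $d$. Then $A\cap H$ is generated by $n-k$ elements, so that
\begin{equation}
\label{eqn:A}
|A|\le d^{n-k}N^k.
\end{equation}
This gives (1). For $A=(\bZ/d)^{n+1}$, inequality \eqref{eqn:A} reads $d^{k+1}\le N^k$, which gives (2). For $A=(\bZ/d)^{n-c}$, it reads $d^{k-c}\le N^k$. If $k\ge c+1$, then
$$
d\le N^{k/(k-c)}\le N^{c+1}.
$$
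This proves (3), and (4) is the case $c=0$.
\end{proof}

\section{Examples and applications}
\label{sect:exam}

\subsection{Fermat hypersurfaces}
\label{sect:fermat}
The group $(\bZ/d)^{n+1}$ acts faithfully on
\begin{equation}
\label{eqn:fermat}
\{x_1^d+\cdots+x_n^d+y^d+z^d=0\}\subset\bP^{n+1},
\end{equation}
which is Fano, hence rationally connected, for $d\le n+1$. For $d=n+1$, every subgroup generated by $n-k$ elements has index at least $(n+1)^{k+1}$. Thus $N$ cannot be replaced by $n+1$ in \eqref{eqn:main}. Similarly, $\bZ/2\times(\bZ/2n)^n$ acts faithfully on the Fano double cover
$$
w^2=x_0^{2n}+\cdots+x_n^{2n}
$$
of $\bP^n$. So any constant replacing $N$ in parts (1) and (4) of Corollary~\ref{coro:main} is at least $2n$.

These examples also show the limits of arguments based on Sylow subgroups. For
$$
d=\mathrm{lcm}(1,2,\ldots,n+1)=e^{n+o(n)},
$$
every Sylow subgroup of $(\bZ/d)^{n+1}$ acts faithfully on some Fano hypersurface \eqref{eqn:fermat}.

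By \cite[Proposition 8]{KZ}, an abelian $p$-group acting on a smooth projective rationally connected $n$-fold has a subgroup of index at most $p^{n/(p-1)}$ with a fixed point. We compare the resulting bound on $d$, for faithful actions of $(\bZ/d)^{n+1}$, with that of Corollary~\ref{coro:main}:
$$
\begin{array}{c|r|r|r|r}
n & 4 & 6 & 8 & 10\\
\hline
\prod_p p^{\lfloor n/(p-1)\rfloor} & 720 & 60480 & 3628800 & 479001600\\
\hline
N(n) & 224 & 648 & 1408 & 2600
\end{array}
$$

\begin{prob}
Does Theorem~\ref{thm:main} hold with $N$ linear in $n$?
\end{prob}

\subsection{Groups of smaller rank}
In Corollary~\ref{coro:main}(4), the rank cannot be lowered. For odd $e\ge 3$, the rational surface
$$
u^2-v^2=x^e-1
$$
carries the automorphism
$$
(u,v,x)\mapsto (u,-v,\zeta_ex),
$$
of order $2e$, where $\zeta_e$ is a primitive $e$-th root of unity. Its $e$-th power fixes a curve of genus $(e-1)/2$, so the action is not linearizable. A tower as in Theorem~\ref{thm:main} is given by
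$$
\bC\subset\bC(x)\subset\bC(u,v,x).
$$
The lower step is split, and the upper step has kernel $\bZ/2$.

\subsection{Birational types and symbols}
Let $G=(\bZ/d)^n$, with $n,d\ge 2$. The group $\cB_n(G)$ is generated by symbols $(b_1,\ldots,b_n)$, where $b_1,\ldots,b_n$ is a basis of the character group $G^\vee$; it is a direct summand of the combinatorial Burnside group \cite{TYZ}. The class of a smooth projective $n$-fold with a faithful $G$-action is the sum, over the fixed points, of the symbols formed by the weights in the tangent space. It is an equivariant birational invariant \cite{KPT}. The classes of {\em rationally connected} varieties behave very differently for small and for large $d$.

\begin{prop}
Let $G=(\bZ/d)^n$.
\begin{enumerate}
\item If $d\le n+1$, then the classes of rationally connected $n$-folds generate a subgroup of $\cB_n(G)$ containing $d\cdot\cB_n(G)$.
\item If $d>N(n)$, then there are exactly $\varphi(d)/2$ equivariant birational types of faithful $G$-actions on rationally connected $n$-folds, where $\varphi$ is Euler's function. Their classes are of the form
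$$
\sum_{\pm}(\pm b_1,\ldots,\pm b_n).
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ act on the hypersurface \eqref{eqn:fermat}, with weight $b_i$ on $x_i$, and trivially on $y$ and $z$. The fixed points are the $d$ points with $x_1=\cdots=x_n=0$, and the class is $d\cdot(b_1,\ldots,b_n)$. This gives (1).

For $d>N(n)$, Corollary~\ref{coro:main} shows that every action is birational to a diagonal action on $(\bP^1)^n$, whose weights $b_1,\ldots,b_n$ form a basis of $G^\vee$. By \cite[Theorem 7.1]{RY}, two such actions are birational if and only if the corresponding generators
$$
b_1\wedge\cdots\wedge b_n\in \wedge^n(G^\vee)\simeq \bZ/d
$$
agree up to sign. This gives (2).
\end{proof}

\subsection{A local application}
Theorem~\ref{thm:main} also bounds the symmetries of Kawamata log terminal singularities.

\begin{coro}
Let $G$ be a finite abelian group acting faithfully on a klt variety $Z$ of dimension $n+1\ge 2$, with a fixed point $z$. Then, for some $0\le k\le n$, it has a subgroup of index at most $N(n)^k$ generated by $n+1-k$ elements.
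\end{coro}

\begin{proof}
There is a $G$-invariant prime divisor $X$ over $z$ that carries the structure of a klt log Fano pair, a {\em Koll\'ar component}; see \cite[Lemma 1 and the proof of Theorem 1]{XuC}. It is rationally connected \cite{Zhang}. The subgroup acting trivially on $X$ is the inertia group of a discrete valuation, hence cyclic. We apply Theorem~\ref{thm:main} to the quotient of $G$ by this subgroup.
\end{proof}

\end{document}
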